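\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\lea}{\lessapprox}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title{On Schr\"odinger maps from surfaces to $S^2$:\\ creation of bubbles and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-constant smooth map from a closed surface, or from the plane, to $S^2$ is the initial datum of a continuum of finite energy weak Schr\"odinger maps. The solutions are obtained by creating harmonic spheres from zero scale, at finitely many points which may be chosen freely where the gradient of the datum does not vanish. The bubbles have size comparable to $t/|\log t|$, with an explicit constant and orientation, and each raises the energy by $4\pi$. Backwards in time, we obtain weak solutions which collapse onto any prescribed non-constant smooth profile. No symmetry is assumed.
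\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed connected Riemannian surface, or the Euclidean plane. This paper deals with the Schr\"odinger map equation
\begin{equation}\label{eq:sm}
\p_t u=\operatorname{div}(u\times\nabla u),\qquad u:I\times\Sigma\to S^2\subset\R^3,
\end{equation}
for which the energy $E(u):=\frac12\int_\Sigma|\nabla u|^2$ is critical. When $\Sigma=\R^2$ we fix $e\in S^2$, we denote by $H^k(\Sigma,S^2)$ the set of maps with $u-e\in H^k$, and we call smooth the maps which belong to all these sets. A \emph{finite energy weak solution} is a distributional solution in $L^\infty_{\rm loc}(I,H^1(\Sigma,S^2))$. Such a solution is continuous in time with values in $L^2$. Every datum in $H^1(\Sigma,S^2)$ has a global one, whose energy is at most that of the datum \cite{SSB,Wa}. A smooth datum also has a smooth solution for a short time \cite{SSB,DiWa}.

For maps from the circle, Jerrard and Smets \cite{JeSm} proved that a weak solution in $L^\infty(I,H^{1/2})$ which starts from a smooth datum coincides with the smooth solution, up to a time-dependent translation. They assume no energy inequality. Our first result says that in two dimensions uniqueness holds only in the trivial case, even among solutions of bounded energy.

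\begin{thm}\label{thm:1}
Let $u_0:\Sigma\to S^2$ be smooth. Equation \eqref{eq:sm} has a unique finite energy weak solution with datum $u_0$ if and only if $u_0$ is constant. Otherwise there is a continuum of global weak solutions with datum $u_0$ and $\sup_tE(u(t))\le E(u_0)+4\pi$, no two of which agree on an interval of the form $(0,T)$.
\end{thm}

We can describe these solutions precisely. Identify $\R^3$ with $\C\times\R$, let $e_3:=(0,1)$, and set, for $Z,x\in\C$ and $z\in\C\setminus\{0\}$,
$$
\Pi(Z):=\frac{(2Z,\,1-|Z|^2)}{1+|Z|^2},\qquad Q_z(x):=\Pi\Big(\frac zx\Big)=\frac{(2z\bar x,\,|x|^2-|z|^2)}{|x|^2+|z|^2}.
$$
The \emph{bubble} $Q_z$ is a harmonic map of energy $4\pi$, size $|z|$ and orientation $\arg z$.

Let $v$ be a smooth solution. A \emph{frame} at $a\in\Sigma$ consists of an isothermal coordinate $x=x_1+ix_2$ centered at $a$, in which the metric is $\varrho\,|dx|^2$ with $\varrho=1+O(|x|^2)$, and of a direct orthonormal basis of $\R^3$ in which $v(0,a)=e_3$. To a frame we attach the complex number
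$$
A:=\big(\p_1v+v\times\p_2v\big)(0,a)\in\C\times\{0\}.
$$
Both orientations of the coordinate are allowed, and replacing $x$ by $\bar x$ changes the sign of the second term. Hence there is a frame with $A\neq0$ at every point where $\nabla v(0,\cdot)\neq0$.

\begin{thm}\label{thm:2}
Let $v$ be a smooth solution of \eqref{eq:sm} near $t=0$. Let $a_1,\dots,a_J\in\Sigma$ be distinct points, equipped with frames such that $A_1,\dots,A_J\neq0$, and set
$$
z_j^*(t):=\frac{iA_j\,t}{\big|\log|t|\big|}.
$$
There exist $T>0$ and a finite energy weak solution $u$ on $[-T,T]$ such that $u(0)=v(0)$, $E(u(t))\le E(v)+4\pi J$, and for $0<|t|\le T$
\begin{equation}\label{eq:asympt}
\Big\|u(t)-v(t)-\sum_{j=1}^J\phi_j\,\big(Q_{z_j^*(t)}-e_3\big)\Big\|_{H^1(\Sigma)}\le C\big|\log|t|\big|^{-1/8}.
\end{equation}
Here the $j$-th term is written in the $j$-th frame, and $\phi_j$ is a fixed cut-off equal to $1$ near $a_j$.
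\end{thm}

\begin{rem}
As $t\uparrow0$ the bubbles collapse simultaneously and leave the profile $v(0)$. They reappear for $t>0$ rotated by the angle $\pi$. A reversal of this kind was predicted by van den Berg and Williams \cite{vBW}, from formal and numerical arguments in the equivariant class.
\end{rem}

\begin{rem}
A solution on $T^2$ is also a solution on $T^d$, $d\ge2$. Apply Theorem \ref{thm:2} to the stationary map $(\cos x_1,\sin x_1,0)$ considered in \cite{JeSm}. The energy of $u(t)$ tends to $E(v)+4\pi J$ as $t\to0$, so $u(t)$ is not a translate of $v(t)$. Thus the estimate of \cite[Theorem 1]{JeSm} fails in every dimension $d\ge2$.
\end{rem}

\begin{rem}
The energy has to increase. Let $u$ be a finite energy weak solution with $u(0)=v(0)$ and $E(u(t))\le E(v)$, and let $w:=u-v$. Then $\frac12\|\nabla w\|_2^2\le\int\Delta v\cdot w$, while
$$
\frac d{dt}\int\Delta v\cdot w=-\int\nabla\Delta v\cdot(w\times\nabla w),\qquad \frac12\frac d{dt}\int|w|^2=-\int(w\times\nabla v)\cdot\nabla w,
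$$
so that $w=0$ by Gronwall's inequality. This is the usual weak-strong argument; see \cite{DuSu} for the damped equation. We do not claim that the solutions of Theorem \ref{thm:2} are smooth, or have constant energy, for $t\neq0$. Nor do we decide uniqueness under the energy inequality for data which are only in $H^1$.
\end{rem}

\subsection{Two densities: Charge and Cauchy--Riemann defect}

In an isothermal coordinate, define
$$
\omega(u):=u\cdot(\p_1u\times\p_2u),\qquad \eta(u):=\p_1u+u\times\p_2u .
$$
The vector $\eta(u)$ is orthogonal to $u$, and $\eta(Q_z)=0$. The following identities are elementary; the first is that of Belavin and Polyakov \cite{BePo}:
\begin{equation}\label{eq:ident}
\tfrac12|\nabla u|^2-\omega(u)=\tfrac12|\eta(u)|^2,\qquad
\sum_{k=1}^2\p_k(u\times\p_ku)=\p_1\big(u\times\eta(u)\big)+\p_2\eta(u).
\end{equation}
The second shows that the motion is driven by $\eta$ alone. A small bubble placed at $a$ is surrounded by the defect $\eta(v)\simeq A$ of the background. On the other hand, $\p_zQ_z$ decays like $1/|x|$, so the bubble has a logarithmically large inertia. The balance between the two suggests the law
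\begin{equation}\label{eq:formal}
8\pi\log\Big(\frac{\sqrt t}{|z|}\Big)\,\dot z\simeq4\pi iA,
\end{equation}
for which $z=0$ is not a rest point. Most of the paper is devoted to a rigorous, integrated version of \eqref{eq:formal}.

\subsection{Comments on uniqueness and on singularities}

On the plane, smooth data of small energy have global smooth solutions \cite{BIKT}. Merle, Rapha\"el and Rodnianski \cite{MRR} in 2013 and Perelman \cite{Pe} in 2014 constructed equivariant solutions which blow up in finite time; see \cite{JXYZ} for further rates. The profile left at the blow-up time is an outcome of those constructions and is not prescribed. Wei, Zhang and Zhou \cite{WZZ} obtained blow-up at several points, without symmetry, in the presence of Gilbert damping. They point out that positive damping is essential to their method.

Non-uniqueness for the damped equation in three dimensions goes back to Alouges and Soyeur \cite{AlSo} in 1992. For the harmonic map heat flow in two dimensions, the creation of a bubble is known as reverse bubbling. It was found in 2002 by Topping \cite{To} and by Bertsch, Dal Passo and van der Hout \cite{BDH}; see also \cite{DPW}. The closest dispersive result is that of Jendrej, Lawrie and Rodriguez \cite{JLR}, who construct equivariant wave maps with prescribed radiation and read the rate from its behavior at the origin. We adopt their point of view. We know of no earlier proof of non-uniqueness for finite energy weak solutions of \eqref{eq:sm} in two dimensions.

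\subsection{Strategy of the proofs and organization}

We insert bubbles with parameters $z_j^*(\eps)$ into $v(\eps)$, solve the equation from time $\eps$ with a negligible amount of damping, and let $\eps\to0$. This compactness scheme goes back to Merle \cite{Me}. The task is to show that the bubbles grow, uniformly in $\eps$. We have no uniform bound above the energy space, and in particular no pointwise smallness of the remainder. Everything is therefore deduced from weak formulations, which are stated in Section \ref{sec:weak}.

In Section \ref{sec:gron} we adapt the functional of Jerrard and Smets. They compare the length of a curve with a circulation, weighted by one minus a squared distance. We compare the energy with the charge, with the same kind of weight. In Section \ref{sec:close} we deduce, with the help of the rigidity theorem of \cite{BMS}, that the solution is within about $\sqrt t$ of a bubble.

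This is not small enough: up to logarithms, the quadratic errors in \eqref{eq:formal} are as large as its right-hand side. We remove them in two stages. In Section \ref{sec:decay} we show that radiation leaves the core, which gains a power of $t$ in time average. The repulsive character of the operator governing $\eta$ is familiar from the equivariant theory \cite{RoSt,GKT,MRR}; here we need it on all angular modes. Next, the left-hand side of \eqref{eq:formal} is not a time derivative, so fast fluctuations of $z$ might build up a drift. In Section \ref{sec:law} we exclude this by an induction on time scales, based on Young's dyadic summation \cite{Yo}, in which the inertia supplies the missing logarithm. The theorems are proved in Sections \ref{sec:th2} and \ref{sec:th1}.

\medskip\noindent{\bf Notation.} We write $B_\rho$ for the disc of radius $\rho$ centered at $0$, $\jy:=(1+|y|^2)^{1/2}$, $\db:=\p_1+i\p_2$, and $\langle h,h'\rangle:=\operatorname{Re}(h\overline{h'})$. We fix a smooth radial function $\varphi$ with values in $[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$, and set $\varphi_\rho:=\varphi(\cdot/\rho)$. The letter $L$ stands for $|\log t|$. We write $X\lesssim Y$ for $X\le CY$ and $X\lea Y$ for $X\le CL^CY$, where $C$ depends only on $\Sigma$, $v$ and the frames. All times belong to $(0,T]$, and $T$ is taken small in terms of these constants.

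\section{Integral formulas for approximate Schr\"odinger maps}\label{sec:weak}

In this section we work in an isothermal coordinate, with Euclidean derivatives and integrals.

\begin{lem}\label{lem:weak}
Let $u$ be a smooth map into $S^2$ such that $\p_tu=\varrho^{-1}u\times\Delta u+f$. For smooth compactly supported functions $\chi$ and $\theta$ of $x$, with values in $\R^3$ and $\R$ respectively,
\begin{align}
\frac d{dt}\int\varrho\,\chi\cdot u&=\int\eta(u)\cdot(u\times\p_1\chi-\p_2\chi)+\int\varrho\,\chi\cdot f,\label{eq:spin}\\
\frac d{dt}\int\theta\,\omega(u)&=\int\mathcal B_\theta(\nabla u,\nabla u)+O\Big(\int|\nabla\theta||\nabla u||f|\Big).\label{eq:charge}
\end{align}
Here $\mathcal B_\theta$ is a smooth field of symmetric bilinear forms, independent of $u$, and $|\mathcal B_\theta|\le C|\db(\varrho^{-1}\db\theta)|$.
\end{lem}

\begin{proof}
Formula \eqref{eq:spin} follows from \eqref{eq:ident}. Formula \eqref{eq:charge} is the conservation law of Papanicolaou and Tomaras \cite{PaTo}. Since three tangent vectors are linearly dependent,
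$$
\p_t\omega=-\p_1\big(\p_tu\cdot(u\times\p_2u)\big)+\p_2\big(\p_tu\cdot(u\times\p_1u)\big).
$$
Let $V:=\varrho^{-1}(-\p_2\theta,\p_1\theta)$. Up to the contribution of $f$, the left-hand side of \eqref{eq:charge} equals
$$
\int V^k\p_ku\cdot\Delta u=-\int\p_lV^k\big(\p_ku\cdot\p_lu-\tfrac12\delta_{kl}|\nabla u|^2\big).
$$
Only the symmetric trace-free part of $\nabla V$ appears. Its entries are multiples of the real and imaginary parts of $\db(V^1+iV^2)=i\db(\varrho^{-1}\db\theta)$.
\end{proof}

We will apply \eqref{eq:spin} to truncations of the Jacobi fields
$$
\chi_{\zeta,h}:=\frac d{d\sigma}\Big|_{\sigma=0}Q_{\zeta+\sigma h},\qquad h\in\C.
$$
Since $\Pi$ is conformal,
\begin{equation}\label{eq:metric}
\chi_{\zeta,h}\cdot\chi_{\zeta,h'}=\frac{4|y|^2\,\langle h,h'\rangle}{(|y|^2+|\zeta|^2)^2}.
\end{equation}
For $|h|=1$ and $\zeta$ in a compact subset of $\C\setminus\{0\}$, the formula for $Q_\zeta$ gives
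\begin{equation}\label{eq:chi}
|\nabla^k\chi_{\zeta,h}|\lesssim\jy^{-1-k}\ \ (k\le2),\qquad |D_\zeta\chi_{\zeta,h}|\lesssim\jy^{-2},\qquad
\chi_{\zeta,h}=\Big(\frac{2h\bar y}{\jy^2},0\Big)+O(\jy^{-2}).
\end{equation}

\begin{lem}\label{lem:jacobi}
Let $Q:=Q_\zeta$, $\chi:=\chi_{\zeta,h}$, and let $U=Q+W$ be a smooth map into $S^2$. Then
$$
\eta(U)\cdot\big(U\times\p_1(\varphi_\rho\chi)-\p_2(\varphi_\rho\chi)\big)
=\eta(U)\cdot\big(\p_1\varphi_\rho\,Q\times\chi-\p_2\varphi_\rho\,\chi\big)+\eta(U)\cdot g,
$$
where $g:=W\times\p_1(\varphi_\rho\chi)-\varphi_\rho\,(\chi\cdot\p_2Q)\,W$.
\end{lem}

\begin{proof}
Differentiating $\eta(Q_{\zeta+\sigma h})=0$ shows that $\p_1\chi+Q\times\p_2\chi=-\chi\times\p_2Q$ is parallel to $Q$. Its vector product with $Q$ therefore vanishes. Since $\chi\cdot Q=0$, this reads $Q\times\p_1\chi-\p_2\chi=(\chi\cdot\p_2Q)Q$. It remains to use $\eta(U)\cdot Q=-\eta(U)\cdot W$.
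\end{proof}

\section{A Gronwall estimate for the approximate solutions}\label{sec:gron}

From now on $v$ and the frames are as in Theorem \ref{thm:2}. Fix $r_0<1/4$ such that the coordinate discs $B_{4r_0}$ around the points $a_j$ are defined and disjoint. On each of them choose $\mathcal O(t,x)\in SO(3)$, smooth up to the boundary, with $\mathcal Oe_3=v$ and $\mathcal O(0,0)={\rm Id}$. We omit the index $j$ when working in a single frame.

For $0<\eps<T$, let $u=u^\eps$ solve the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{eq:llg}
\p_tu=u\times\Delta_\Sigma u+f,\qquad f:=-\eps^{20}\,u\times(u\times\Delta_\Sigma u),
\end{equation}
with the smooth datum
$$
u(\eps,x):=\mathcal O(\eps,x)\,\Pi\Big(\varphi_{r_0}(x)\frac{z^*(\eps)}x\Big)\ \text{ in each disc},\qquad u(\eps):=v(\eps)\ \text{ elsewhere}.
$$
We use the following known fact; see \cite{GuHo} for closed surfaces and \cite{LiZh} for the plane.

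\medskip\noindent{\bf Fact A.} {\it Equation \eqref{eq:llg} has a smooth solution on a maximal interval $[\eps,T_\eps)$. If $T_\eps<\infty$ then energy concentrates, that is, $\inf_{R>0}\limsup_{t\uparrow T_\eps}\sup_{a\in\Sigma}\int_{B(a,R)}|\nabla u(t)|^2>0$.}

\medskip
We have $E(u(\eps))\to E(v)+4\pi J$ as $\eps\to0$, and $\frac d{dt}E(u)=-\eps^{20}\|u\times\Delta_\Sigma u\|_2^2$. Hence
\begin{equation}\label{eq:f}
E(u(t))\le E(u(\eps))\lesssim1,\qquad \|f\|_{L^2([\eps,T_\eps)\times\Sigma)}\lesssim\eps^{10}.
\end{equation}
Set $w:=u-v$ and, in each disc, $\tilde u:=\mathcal O^{-1}u$, so that $w=\mathcal O(\tilde u-e_3)$. The difference $\eta(u)-\mathcal O\eta(\tilde u)$ is a smooth function of $(t,x,\tilde u)$ which equals $\eta(v)$ when $\tilde u=e_3$. Therefore
\begin{equation}\label{eq:tilde}
|\tilde u-e_3|=|w|,\qquad \nabla w=\mathcal O\nabla\tilde u+O(|w|),\qquad \eta(u)-\eta(v)=\mathcal O\eta(\tilde u)+O(|w|).
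\end{equation}

Let $\kappa_j$ be a smooth function supported in the $j$-th disc, equal to $1-|x|^2$ on $B_{2r_0}$, with values in $[0,1)$ away from $a_j$. Let $\kappa:=\sum_j\kappa_j$. With $\eta_j$ and $\omega_j$ computed in the $j$-th coordinate, define
$$
G(t):=\frac12\int_\Sigma(1-\kappa)|\nabla w|^2+\frac12\sum_j\int\kappa_j|\eta_j(u)-\eta_j(v)|^2\,dx,\qquad X(t):=\int_\Sigma|w||\nabla w|.
$$

\begin{prop}\label{prop:gron}
For $t\in[\eps,T]\cap[\eps,T_\eps)$ we have $\|w(t)\|_2\lesssim t$ and $G(t)\lesssim t/L+X(t)\lesssim t$.
\end{prop}

\begin{proof}
Let $\lambda:=\eps/|\log\eps|$. At time $\eps$, $w$ is supported in the discs, where $|w|\lesssim\lambda/(\lambda+|x|)$ and $|\nabla w|\lesssim\lambda/(\lambda+|x|)^2$. Moreover $\eta(\tilde u)$ vanishes on $B_{r_0}$ and is $O(\lambda)$ elsewhere. Thus
\begin{equation}\label{eq:init}
\|w(\eps)\|_2\lesssim\eps,\qquad \|w(\eps)\|_1+X(\eps)+G(\eps)\lesssim\lambda\le t/L.
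\end{equation}
Since $\frac12\frac d{dt}\|w\|_2^2=-\int(w\times\nabla v)\cdot\nabla w+\int f\cdot w$, we obtain $\|w(t)\|_2\lesssim t$ from \eqref{eq:f}. In particular $X(t)\lesssim t$. If $Y\in H^3(\Sigma,\R^3)$ does not depend on time, then
$$
\frac d{dt}\int Y\cdot w=-\int\nabla Y\cdot(w\times\nabla u+v\times\nabla w)+\int Y\cdot f.
$$
We integrate by parts in the term containing $\nabla w$ and find
\begin{equation}\label{eq:Y}
\Big|\int Y\cdot w(t)\Big|\lesssim(\lambda+t^2)\|Y\|_{H^3}\lesssim\frac tL\|Y\|_{H^3}.
\end{equation}

Consider now the functional
$$
F(u):=E(u)-\sum_j\int\kappa_j\,\omega_j(u)\,dx=\frac12\int_\Sigma(1-\kappa)|\nabla u|^2+\frac12\sum_j\int\kappa_j|\eta_j(u)|^2\,dx.
$$
We expand the squares, using $\eta(u)-\eta(v)=\p_1w+v\times\p_2w+w\times\p_2v+w\times\p_2w$, and integrate by parts in the terms which are linear in $w$. This gives
\begin{equation}\label{eq:FG}
F(u)-F(v)=G+\int Y_t\cdot w+O(X),
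\end{equation}
where $Y_t$ depends only on $v(t)$ and is bounded in $H^3$.

Near $a_j$ we have $\db(\varrho^{-1}\db\kappa_j)=-2x\,\db\varrho^{-1}=O(|x|^2)$. Hence $|\mathcal B_{\kappa_j}|\lesssim1-\kappa$ everywhere. We apply \eqref{eq:charge} to $u$ and to $v$, and integrate by parts in the cross term $\mathcal B_{\kappa_j}(\nabla v,\nabla w)$. Since $E(u)$ does not increase and $E(v)$ is constant,
$$
\frac d{dt}\big(F(u)-F(v)\big)\le C\big(G+\|w\|_2+\|f\|_2\big).
$$
With \eqref{eq:init}, \eqref{eq:Y} and \eqref{eq:FG}, this yields $G(t)\lesssim t/L+X(t)+\int_\eps^tG$. Gronwall's inequality first gives $G(t)\lesssim t$. The integral is then $O(t^2)$, and the conclusion follows.
\end{proof}

\section{Measuring the closeness to a bubble}\label{sec:close}

Let $\mathcal M$ be the set of maps $RQ_\lambda(\cdot-b)$ with $R\in SO(3)$, $\lambda>0$ and $b\in\C$. We use the rigidity theorem of Bernand-Mantel, Muratov and Simon \cite{BMS}, which by \eqref{eq:ident} may be stated as follows.

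\medskip\noindent{\bf Fact B.} {\it If $m\in H^1_{\rm loc}(\R^2,S^2)$ has finite energy and $\int\omega(m)=4\pi$, there exists $Q\in\mathcal M$ such that $\|\nabla(m-Q)\|_2\le C\|\eta(m)\|_2$, where $C$ is an absolute constant.}

\medskip
There is an absolute constant $d_0>0$ such that
\begin{equation}\label{eq:d0}
\big\|\nabla\big(RQ_\lambda(\cdot-b)-Q_z\big)\big\|_{L^2(\R^2)}\le2d_0\quad\Longrightarrow\quad\tfrac12|z|\le\lambda\le2|z|,\quad|b|\le|z|.
\end{equation}
Indeed we may take $z=1$. The norm vanishes only if $(\lambda,b)=(1,0)$, and $\nabla Q_\lambda(\cdot-b)$ tends weakly to $0$ when $(\lambda,b)$ leaves all compact subsets of $(0,\infty)\times\C$. We will decrease $d_0$ twice, by amounts depending only on $\Sigma$. Define the continuous function
$$
d(t):=\max_j\big\|\nabla\big(\tilde u_j(t)-Q_{z_j^*(t)}\big)\big\|_{L^2(B_{r_0})},
$$
which vanishes at $t=\eps$. In Sections \ref{sec:close} to \ref{sec:law} we assume that
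\begin{equation}\label{eq:boot}
d(t)\le d_0\quad\text{on }[\eps,T'],\qquad\text{for some }T'\le T\text{ with }T'<T_\eps.
\end{equation}

\begin{prop}\label{prop:close}
In each frame and for each $t\in[\eps,T']$ there exists $z=z(t)$, with $\frac12\le|z/z^*(t)|\le2$ and $z(\eps)=z^*(\eps)$, such that
\begin{gather}
\|\eta(u)-\eta(v)\|_{L^2(B_{r_0})}\lesssim\sqrt t\,L^{-1/4},\label{eq:c1}\\
\|\nabla(\tilde u-Q_z)\|_{L^2(B_{r_0})}+\Big\|\frac{\tilde u-Q_z}{|z|+|x|}\Big\|_{L^2(B_{r_0})}\lea\sqrt t,\label{eq:c2}\\
\int_{B_r}|\nabla(\tilde u-Q_z)|\lesssim r\sqrt t\,L^{-1/4}+t^{3/2}L^C\qquad\text{for }r\le r_0.\label{eq:c3}
\end{gather}
\end{prop}

No regularity of $t\mapsto z(t)$ will be needed. The proof uses a Hardy type inequality.

\begin{lem}\label{lem:hardy}
Let $Q=RQ_\lambda(\cdot-b)$ with $\lambda\le\frac12$ and $|b|\le2\lambda$. If $Q+W$ takes its values in $S^2$, then
$$
\big\|W/(\lambda+|x|)\big\|_{L^2(B_1)}\le C|\log\lambda|^{3/2}\|\nabla W\|_{L^2(\R^2)}.
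$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:hardy}]
Rescale so that the bubble has size $1$, and let $c$ be the mean of $W$ on $B_1$. Since $|Q+W|=1$, we have $\big|2c\cdot Q+|c|^2\big|\le C|W-c|$. The functions $1,Q^1,Q^2,Q^3$ are linearly independent on $B_1$, and $(R,b)$ ranges over a compact set. Poincar\'e's inequality thus gives $|c|\le C\|\nabla W\|_2$. Applying it on successive dyadic discs, we get $2^{-k}\|W\|_{L^2(B_{2^k})}\le C(1+k)\|\nabla W\|_2$. It remains to sum the squares over $1\le2^k\le2/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:close}]
{\bf Step 1: Finding a bubble.} By \eqref{eq:tilde} there is $r\in(r_0,2r_0)$ such that $\|\tilde u-e_3\|^2_{H^1(\p B_r)}\lesssim G+t^2$. On this circle we may therefore write $\tilde u=\Pi(Z)$ with $Z$ uniformly small. Extend $Z$ outside $B_r$ as a function of the angle alone, multiplied by a radial cut-off. We obtain a map $m:\R^2\to S^2$, equal to $\tilde u$ on $B_r$ and to $e_3$ near infinity, such that
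$$
\int_{|x|>r_0}|\nabla m|^2+\int_{\R^2}|\eta(m)|^2\lesssim G+t^2\lesssim t.
$$
By \eqref{eq:boot}, $\|\nabla(m-Q_{z^*})\|_2\le d_0+C\sqrt t$. Hence $\int\omega(m)=4\pi+O(d_0)+O(\sqrt t)$ by \eqref{eq:ident}. This integral belongs to $4\pi\mathbb Z$, so it equals $4\pi$ if $d_0$ and $T$ are small. Fact B provides $Q=RQ_\lambda(\cdot-b)$ such that $W:=m-Q$ satisfies $\|\nabla W\|_2^2\lesssim G+t^2$. By \eqref{eq:d0} and Lemma \ref{lem:hardy},
\begin{equation}\label{eq:W}
\tfrac12\le\frac\lambda{|z^*|}\le2,\qquad|b|\le2\lambda,\qquad|\nabla Q|\lesssim\frac\lambda{(\lambda+|x|)^2},\qquad\Big\|\frac W{\lambda+|x|}\Big\|_{L^2(B_1)}\lea\sqrt t.
\end{equation}

\step{Step 2: A logarithmic gain.} We split at $|x|=\sqrt{t\lambda}$, using $|w|\le2$ inside and $\|w\|_2\lesssim t$ outside, and find $\int_{B_{r_0}}|w||\nabla Q|\lesssim\sqrt{t\lambda}$. All other contributions to $X$ are $O(t^{3/2})$, by \eqref{eq:tilde} and Step 1 applied in every frame. So $X\lesssim t/\sqrt L$, and Proposition \ref{prop:gron} gives
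\begin{equation}\label{eq:gain}
G+\|\nabla W\|_2^2\lesssim t/\sqrt L.
\end{equation}
This contains \eqref{eq:c1}.

\step{Step 3: The value at infinity.} On the annulus $r_0/2<|x|<r_0$ we have $\|\tilde u-e_3\|_2\lesssim t$, $\|W\|_2\lea\sqrt t$ and $|Q-Re_3|\lesssim\lambda$. Hence $|Re_3-e_3|\lea\sqrt t$, and we may write
$$
Q=R'Q_z(\cdot-b),\qquad|z|=\lambda,\qquad|R'-{\rm Id}|\lea\sqrt t.
$$

\step{Step 4: The center.} Fix $t$ and let $\theta:=x_k\varphi_{\sqrt t}$, $k\in\{1,2\}$. Then $|\mathcal B_\theta|\lesssim t^{-1/2}$ on the annulus $\sqrt t\le|x|\le2\sqrt t$, and $|\mathcal B_\theta|\lesssim\sqrt t$ elsewhere. By Step 1, the energy of $u$ in this annulus is $O(t)$ at all times in $[\eps,t]$. So \eqref{eq:charge} gives
$$
\Big|\int\theta\,\omega(u(t))-\int\theta\,\omega(u(\eps))\Big|\lesssim t^{3/2}.
$$
On the other hand,
$$
|\omega(u)-\omega(Q)|\lesssim1+|\nabla Q|+|W||\nabla Q|^2+|\nabla W||\nabla Q|+|\nabla W|^2.
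$$
Multiply by $|x|$ and integrate over $B_{2\sqrt t}$. Since $\||x|\nabla Q\|_{L^2(B_1)}\lesssim t$, the result is $\lea t^{3/2}$ by \eqref{eq:W} and \eqref{eq:gain}. Also $\int\theta\,\omega(Q)=4\pi b_k+O(\lambda^2/\sqrt t)$, because $\omega(Q)$ is radial about $b$. At time $\eps$ the same computation applies with $W=0$ and $b=0$. We conclude that $|b|\lea t^{3/2}$.

\step{Step 5: Conclusion.} By Steps 3 and 4, $|Q-Q_z|\lea\sqrt t$ and $|\nabla(Q-Q_z)|\lea\sqrt t\,\lambda/(\lambda+|x|)^2$. With \eqref{eq:W} and \eqref{eq:gain} this yields \eqref{eq:c2} and \eqref{eq:c3}. At $t=\eps$ both hold trivially with $z=z^*(\eps)$.
\end{proof}

\section{The heart of the argument: Local decay of the defect}\label{sec:decay}

Fix a frame and two times $\eps\le t_1<t_2\le\min(2t_1,T')$. In this section and the next, $L:=|\log t_1|$ and
$$
\ell:=\frac{t_1}L,\qquad\delta:=\sqrt{t_1}\,L^{-1/4},\qquad\rho_*:=\frac{\sqrt{t_1}}\ell,\qquad s_*:=\frac{t_2-t_1}{\ell^2},\qquad\beta:=\frac1{500}.
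$$
Every positive power of $\delta$ absorbs every power of $L$, and
\begin{equation}\label{eq:scales}
\ell\le\delta^2,\qquad\delta\rho_*=L^{3/4},\qquad\ell\rho_*^2=L,\qquad s_*\le\rho_*^2.
\end{equation}
We zoom in on the bubble. For $s\in[0,s_*]$ and $y\in\BB:=B_{2\rho_*}$ let
$$
U(s,y):=u(t_1+\ell^2s,\ell y),\qquad\zeta(s):=z(t_1+\ell^2s)/\ell,\qquad\eta:=\eta(U).
$$
Then $\zeta$ stays in a fixed compact annulus of $\C\setminus\{0\}$. Lemma \ref{lem:weak} applies to $U$, with a rescaled conformal factor and force which we still call $\varrho$ and $f$. By \eqref{eq:f} they satisfy
\begin{equation}\label{eq:small}
|\varrho-1|+|\nabla\varrho|\lesssim t_1\ \text{ on }\BB,\qquad\int_0^{s_*}\|f\|_{L^2(\BB)}\,ds\lesssim\rho_*\eps^{10}\lesssim\delta^{10}.
\end{equation}
Let $\|W\|_*:=\|\nabla W\|_{L^2(\BB)}+\|W/\jy\|_{L^2(\BB)}$. In the region considered, $|\mathcal O-{\rm Id}|+|\eta(v)-A|\lesssim\sqrt{t_1}$ and $|\nabla_y\mathcal O|\lesssim\ell$. Proposition \ref{prop:close} therefore gives
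\begin{gather}
\|\eta-\ell A\|_{L^2(\BB)}\lesssim\delta,\qquad\|\eta\|_{L^2(\BB)}+\|U-Q_\zeta\|_*\lea\delta,\label{eq:r1}\\
\int_{B_{2\rho}}|\nabla(U-Q_\zeta)|\lesssim\delta\rho+\ell\rho^2\qquad\text{for }\delta^{-\beta/4}\le\rho\le\rho_*.\label{eq:r2}
\end{gather}

We first record a crude bound on the motion of $\zeta$.

\begin{lem}\label{lem:drift}
For $s,s'\in[0,s_*]$ we have $|\zeta(s)-\zeta(s')|+\|U(s)-Q_{\zeta(s')}\|_*\lea\delta(1+|s-s'|)$.
\end{lem}

\begin{proof}
Write $\zeta,\zeta'$ for the two values, and apply \eqref{eq:spin} between $s'$ and $s$ with $\chi:=\varphi\,(Q_\zeta-Q_{\zeta'})$. With \eqref{eq:r1} we get
$$
|\zeta-\zeta'|^2\lesssim\int\varrho\,\chi\cdot(Q_\zeta-Q_{\zeta'})\lea|\zeta-\zeta'|\,\delta(1+|s-s'|).
$$
Finally $\|Q_\zeta-Q_{\zeta'}\|_*\lesssim|\zeta-\zeta'|$.
\end{proof}

The main estimate of this section improves \eqref{eq:r1}, in time average, for the weak local norm
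$$
N(s):=\sup\Big\{\Big|\int\eta(s)\cdot g\Big|\ :\ g\in H^1_0(\BB,\R^3),\ \|\jy g\|_2+\|\nabla g\|_2\le1\Big\}.
$$

\begin{prop}\label{prop:decay}
For every interval $I\subset[0,s_*]$ we have $\int_IN\,ds\lesssim\delta^{1+\beta}|I|+\delta^{7/8}$.
\end{prop}

It will follow from a linear estimate. With $\mu:=2/\jy^2$ and $y=re^{i\vartheta}$, let
$$
\cA:=\mu\,\db\,\mu^{-1}=\db+\mu y,\qquad H:=\cA\cA^*=-\Delta+2\mu(1+i\p_\vartheta).
$$
The operator $H$ is self-adjoint and non-negative on $L^2(\R^2,\C)$, and its coefficients are bounded together with all their derivatives. Hence $e^{-isH}$ is bounded on each $H^k$, $k\in\mathbb Z$, uniformly in $s$.

\begin{lem}\label{lem:virial}
For $\Theta\ge1$ and $q\in H^1(\R^2,\C)$,
$$
\int_0^\Theta\!\!\int\frac{|y|^2}{\jy^7}\,\big|e^{-isH}q\big|^2\,dy\,ds\le C\,\Theta^{2/3}\|q\|_{H^1}^2.
$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:virial}]
The angular modes are orthogonal and invariant. We may thus assume that $q$ is a smooth function of the form $q_n(r)e^{in\vartheta}$, provided the constants do not depend on $n$. On this mode $H=-\p_r^2-r^{-1}\p_r+V_n$, with $V_n:=n^2/r^2-2(n-1)\mu$. Let $\nu:=\mu r^2\in[0,2)$. Then
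$$
-V_n'=\frac2{r^3}\big(n^2-(n-1)\nu^2\big).
$$
The bracket is at least $\nu^2$ for $n\le0$, and equals $1$ for $n=1$. For $n\ge2$ it equals $(n-2)^2+(n-1)(4-\nu^2)$. In all cases $-V_n'\ge c\,\nu^2(2-\nu)/r^3=8c\,r\jy^{-6}$.

Let $\Phi(r):=K\sqrt{K^2+r^2}$ with $K\ge1$. Then $r/\jy\le\Phi'\le K$, $\Phi''\ge0$ and $|\Delta^2\Phi|\le CK^{-2}$. The virial identity for $q_s:=e^{-isH}q$ reads
$$
\frac d{ds}\operatorname{Im}\int\Phi'\,\overline{q_s}\,\p_rq_s=\int2\Phi''|\p_rq_s|^2-\Phi'V_n'|q_s|^2-\tfrac12\Delta^2\Phi\,|q_s|^2.
$$
The quantity to be estimated is therefore at most $C(K+\Theta K^{-2})\|q\|_{H^1}^2$. Take $K=\Theta^{1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $\Theta:=\delta^{-1/8}$. Since $\beta<1/480$, it suffices to prove that
\begin{equation}\label{eq:window}
\int_IN\,ds\lea\delta\,\Theta^{1-1/60}\qquad\text{when }|I|\le\Theta.
\end{equation}
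We translate time so that $I$ starts at $0$. After a rotation of the target and a parabolic dilation by a factor comparable to $1$, we may assume that $\zeta(0)=1$. Set $Q:=Q_1$, $W:=U-Q$ and $K:=\Theta^2$. By Lemma \ref{lem:drift},
\begin{equation}\label{eq:WK}
\|W(s)\|_{H^1(B_{2K})}\lea\delta\Theta^3\qquad\text{for }s\in I.
\end{equation}

\step{Step 1: The equation for the defect.} We have $|\p_1Q|=\mu$. Let $\mathbf e:=\p_1Q/\mu$, and call $Y\cdot\mathbf e+i\,Y\cdot(Q\times\mathbf e)$ the component of a vector field $Y$. Let $\xi$ and $\psi$ be the components of $W$ and $\eta$. On fields tangent along $Q$, the operation $Q\times$ becomes multiplication by $i$, and the covariant derivatives become $D_k=\p_k+i\alpha_k$ with $\alpha_k$ real. The operator $D_1+iD_2$ annihilates the component $\mu$ of $\p_1Q$, as is seen by differentiating $\eta(Q)=0$. Hence $D_1+iD_2=\cA$ and $D_1-iD_2=-\cA^*$.

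Now $\eta=\p_1W+Q\times\p_2W+W\times\p_2Q+W\times\p_2W$ and $W\cdot Q=-\frac12|W|^2$. It follows that
$$
\Psi:=\cA(\varrho\,\xi)=\psi+R_1,\qquad|R_1|\lesssim(|W|+t_1)(|W|+|\nabla W|).
$$
Next we take the component of $\varrho\,\p_sU=\p_1(U\times\eta)+\p_2\eta+\varrho f$. Since $U\times\eta=Q\times\eta+W\times\eta$ and $\eta\cdot Q=-\eta\cdot W$, we get
$$
\varrho\,\p_s\xi=-i\cA^*\psi+\p_1R_2+R_3+R_4,\qquad|R_2|+|R_3|\lesssim|W||\eta|,\quad|R_4|\lesssim|f|.
$$
Applying $\varphi_K\cA$ leads to
\begin{equation}\label{eq:Psi}
(\p_s+iH)(\varphi_K\Psi)=i[H,\varphi_K]\psi+iH(\varphi_KR_1)+\varphi_K\cA(\p_1R_2+R_3+R_4).
\end{equation}
By \eqref{eq:r1} and \eqref{eq:WK}, the norms of $R_1,R_2,R_3$ in $L^1(B_{2K})$ are $\lea\delta^2\Theta^6$. Recall that $L^1\subset H^{-2}$. The commutator term is $\lea\delta/K$ in $H^{-1}$, and $R_4$ is controlled by \eqref{eq:small}. We apply Duhamel's formula in $H^{-4}$ to \eqref{eq:Psi}. With $\psi_0:=\varphi_K\psi(0)$, we obtain for $s\in I$
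\begin{equation}\label{eq:duh}
\big\|\varphi_K\psi(s)-e^{-isH}\psi_0\big\|_{H^{-4}}\lea\frac{\delta\Theta}K+\delta^2\Theta^7=\frac{2\delta}\Theta,\qquad\|\psi_0\|_2\lea\delta.
\end{equation}

\step{Step 2: Testing.} Let $g$ be as in the definition of $N$, and let $\sigma:=\Theta^{-1/30}$. Mollify $g$ at scale $\sigma$, and multiply by a cut-off equal to $1$ for $\sigma\le|y|\le1/\sigma$. This produces $g_1$, supported in $\{\sigma/2\le|y|\le2/\sigma\}\subset B_K$, with
$$
\|g-g_1\|_2\lesssim\sigma^{1/2},\qquad\|g_1\|_{H^k}\lesssim\sigma^{-k}\quad(0\le k\le4).
$$
Here we used $H^1\subset L^4$ near the origin and the weight $\jy$ at infinity. Let $\gamma$ be the component of $g_1$. Then
$$
\int\eta\cdot g=\int\eta\cdot(g-g_1)-\int(\eta\cdot W)(g_1\cdot Q)+\operatorname{Re}\int\psi\bar\gamma .
$$
The first term is $\lea\delta\sigma^{1/2}$. The second is $\lea\delta^2\Theta^3\sigma^{-2}\le\delta\sigma^{1/2}$. By \eqref{eq:duh}, replacing $\psi$ by $e^{-isH}\psi_0$ in the third costs $\lea\sigma^{-4}\delta/\Theta\le\delta\sigma^{1/2}$. With $q:=(1+H)^{-1}\psi_0$, what remains is bounded by
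$$
\Big|\int e^{-isH}q\ \overline{(1+H)\gamma}\Big|\lesssim\sigma^{-9/2}\,\big\||y|\jy^{-7/2}e^{-isH}q\big\|_2,
$$
because the weight is $\gtrsim\sigma^{5/2}$ on the support of $\gamma$. These bounds do not depend on $g$. Lemma \ref{lem:virial} and the Cauchy--Schwarz inequality give
$$
\int_IN\,ds\lea\delta\sigma^{1/2}\Theta+\delta\sigma^{-9/2}\Theta^{5/6}=2\delta\,\Theta^{1-1/60},
$$
which is \eqref{eq:window}.
\end{proof}

\section{The law of motion of the bubble}\label{sec:law}

We keep the notation of Section \ref{sec:decay}, and prove the integrated form of \eqref{eq:formal}.

\begin{prop}\label{prop:law}
We have $\big|z(t_2)-z(t_1)-iA(t_2-t_1)/L\big|\lesssim t_1L^{-9/8}$.
\end{prop}

\begin{proof}
Let $\tau_0:=\delta^{-\beta/2}$ and $n_*:=\lceil s_*/\tau_0\rceil$. For $0\le k\le n_*$ set
$$
s_k:=\min(k\tau_0,s_*),\qquad\zeta_k:=\zeta(s_k),\qquad W_k:=U(s_k)-Q_{\zeta_k},
$$
and let $\Delta_k:=\zeta_{k+1}-\zeta_k$ for $k<n_*$. By Lemma \ref{lem:drift}, $|\Delta_k|\lea\delta\tau_0$. For $\sqrt{\tau_0}\le\rho\le\rho_*$ define the inertia
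$$
M_\rho(\zeta):=\int\varrho\,\varphi_\rho\,\frac{4|y|^2}{(|y|^2+|\zeta|^2)^2}\,dy=8\pi\log\rho+O(1).
$$
It satisfies $M_\rho\gtrsim L$, whereas its Lipschitz constant with respect to $\zeta$ is $O(1)$.

\step{Step 1: One time step.} Fix $\rho$ and a unit vector $h\in\C$. Let $P_k(Y):=\int\varrho\,\varphi_\rho\,\chi_{\zeta_k,h}\cdot Y$. We compute the increment of $P_k(U)$ on $[s_k,s_{k+1}]$ in two ways.

First we use \eqref{eq:spin} and Lemma \ref{lem:jacobi}, with $\zeta=\zeta_k$. By \eqref{eq:chi} and Lemma \ref{lem:drift}, the field $g$ of Lemma \ref{lem:jacobi} satisfies
$$
\|\jy g\|_2+\|\nabla g\|_2\lesssim\|U-Q_{\zeta_k}\|_*\lea\delta\tau_0.
$$
The other field in that lemma is supported in $\{\rho\le|y|\le2\rho\}$, where
$$
\p_1\varphi_\rho\,Q\times\chi-\p_2\varphi_\rho\,\chi=\Big(\frac{2ih}r\,\p_r\varphi_\rho,\,0\Big)+O(\rho^{-3}).
$$
The function $r^{-1}\p_r\varphi_\rho$ has integral $-2\pi$ and $L^2$ norm $O(1/\rho)$. So \eqref{eq:r1} gives
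\begin{equation}\label{eq:flux}
\frac d{ds}P_k(U)=\langle4\pi i\ell A,h\rangle+O\Big(\frac\delta\rho+L^C\delta\tau_0N+L\|f\|_{L^2(\BB)}\Big).
\end{equation}

Second, we expand $Q_{\zeta_{k+1}}-Q_{\zeta_k}=\chi_{\zeta_k,\Delta_k}+O(|\Delta_k|^2\jy^{-2})$ and use \eqref{eq:metric}. By \eqref{eq:chi} and \eqref{eq:r1}, we also have $|(P_{k+1}-P_k)(W_{k+1})|\lesssim|\Delta_k|\int_\BB|W_{k+1}|\jy^{-2}\lea\delta|\Delta_k|$. Hence
\begin{equation}\label{eq:incr}
\begin{split}
P_k(U(s_{k+1}))-P_k(U(s_k))={}&M_\rho(\zeta_k)\langle\Delta_k,h\rangle+P_{k+1}(W_{k+1})-P_k(W_k)\\
&+O\big(|\Delta_k|^2+L^C\delta|\Delta_k|\big).
\end{split}
\end{equation}
On $\BB$ we have $\varrho\,\chi_{\zeta_k,h}=(2h\bar y/\jy^2,0)+O(\jy^{-2})$, and the main term has mean zero on circles. Poincar\'e's inequality in $L^1$ on each circle and \eqref{eq:r2} give
\begin{equation}\label{eq:ends}
|P_k(W_k)|\lesssim\int_{B_{2\rho}}|\nabla W_k|+L^C\delta\lesssim\delta\rho+\ell\rho^2.
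\end{equation}

\step{Step 2: Summation.} Let $0\le m<n\le n_*$ and $\tau:=(n-m)\tau_0$. We claim that
\begin{equation}\label{eq:sum}
\Big|\sum_{k=m}^{n-1}M_\rho(\zeta_k)\Delta_k-4\pi i\ell A\,(s_n-s_m)\Big|\lesssim\delta\rho+\ell\rho^2+\frac{\delta\tau}\rho+\frac{\delta^2\tau}L.
\end{equation}
By Proposition \ref{prop:decay},
$$
L^C\delta\tau_0\int_{s_m}^{s_n}N\,ds\lesssim L^C\big(\delta^{2+\beta/2}\tau+\delta^{15/8-\beta/2}\big)\lesssim\frac{\delta^2\tau}L+\delta.
$$
Since $h$ is arbitrary, \eqref{eq:flux}--\eqref{eq:ends} thus prove \eqref{eq:sum} with the additional term $\sum_k(|\Delta_k|^2+L^C\delta|\Delta_k|)$ on the right. Apply this provisional inequality with $n=m+1$ and $\rho=\sqrt{\tau_0}$. The additional term is then $\lea\delta^2\tau_0^2$, and we obtain $L|\Delta_m|\lesssim\delta\sqrt{\tau_0}$ for every $m$. With this improved bound, the additional term is in general
$$
\lesssim\frac\tau{\tau_0}\Big(\frac{\delta^2\tau_0}{L^2}+L^C\delta^2\sqrt{\tau_0}\Big)\lesssim\frac{\delta^2\tau}L,
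$$
and \eqref{eq:sum} follows.

\step{Step 3: Induction on time scales.} We wish to freeze the coefficient in \eqref{eq:sum}. For integers $p\ge0$ let
$$
\tau_p:=2^p\tau_0,\qquad b_p:=\delta\sqrt{\tau_p}+\ell\tau_p,\qquad\Omega_p:=\max_{0\le n-m\le2^p}|\zeta_n-\zeta_m|,
$$
and let $\mathcal D(m,n):=\sum_{k=m}^{n-1}\big(M_\rho(\zeta_k)-M_\rho(\zeta_m)\big)\Delta_k$. We have $\mathcal D(m,m+1)=0$, and for $m<l<n$
$$
\mathcal D(m,n)=\mathcal D(m,l)+\mathcal D(l,n)+\big(M_\rho(\zeta_l)-M_\rho(\zeta_m)\big)(\zeta_n-\zeta_l).
$$
Repeated bisection gives, uniformly in $\rho$,
\begin{equation}\label{eq:young}
|\mathcal D(m,n)|\lesssim\Lambda_p:=\sum_{p'<p}2^{p-p'}\Omega_{p'}^2\qquad\text{if }n-m\le2^p.
\end{equation}
If $\tau_p\le\rho_*^2$, then \eqref{eq:sum} with $\rho=\sqrt{\tau_p}$, together with \eqref{eq:scales} and \eqref{eq:young}, yields
\begin{equation}\label{eq:rec}
L\,\Omega_p\le C_0(b_p+\Lambda_p).
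\end{equation}
We claim that $L\Omega_p\le2C_0b_p$ whenever $\tau_p\le\rho_*^2$. Let $p$ satisfy $\tau_p\le2\rho_*^2$, and assume the claim for all $p'<p$. Then $p\lesssim L$, $\delta\sqrt{\tau_p}\lesssim L^{3/4}$ and $\ell\tau_p\lesssim L$, so that
\begin{equation}\label{eq:Lambda}
\Lambda_p\lesssim\frac{C_0^2}{L^2}\big(p\,\delta^2\tau_p+\ell^2\tau_p^2\big)\lesssim C_0^2L^{-1/4}b_p.
\end{equation}
If $T$ is small, this implies $\Lambda_p\le b_p$, and \eqref{eq:rec} closes the induction. In particular \eqref{eq:Lambda} holds whenever $\tau_p\le2\rho_*^2$. We apply it to the least $p$ with $2^p\ge n_*$, and get $|\mathcal D(0,n_*)|\lesssim L^{3/4}$.

\step{Step 4: Conclusion.} Take $m=0$, $n=n_*$ and $\rho:=\rho_*L^{-1/8}$ in \eqref{eq:sum}. By \eqref{eq:scales}, the four error terms are $O(L^{5/8})$, $O(L^{3/4})$, $O(L^{7/8})$ and $O(L^{1/2})$. With Step 3 we obtain
$$
M_\rho(\zeta_0)\big(\zeta(s_*)-\zeta(0)\big)=4\pi i\ell As_*+O(L^{7/8}).
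$$
Here $M_\rho(\zeta_0)=4\pi L+O(\log L)$ and $\ell s_*\le L$. Hence $\zeta(s_*)-\zeta(0)=i\ell As_*/L+O(L^{-1/8})$, and it remains to multiply by $\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:th2}

\noindent{\bf Step 1: Improving the bootstrap assumption.} Assume \eqref{eq:boot}. The estimate of Proposition \ref{prop:law} also holds for $z^*$ in place of $z$, by direct computation. Since $z(\eps)=z^*(\eps)$, summation over the intervals $[2^k\eps,2^{k+1}\eps]\cap[\eps,t]$ gives $|z(t)-z^*(t)|\lesssim t|\log t|^{-9/8}$. With \eqref{eq:c2}, we obtain
\begin{equation}\label{eq:d}
d(t)\le C|\log t|^{-1/8}\le d_0/2\qquad\text{on }[\eps,T'],
\end{equation}
provided $T$ is small, independently of $\eps$ and $T'$. By continuity, \eqref{eq:d} holds on $[\eps,T]\cap[\eps,T_\eps)$.

\step{Step 2: The approximate solutions live up to time $T$.} Suppose that $T_\eps\le T$. By \eqref{eq:d} and Proposition \ref{prop:gron}, there is a small $R>0$, depending on $\eps$, such that $\int_{B(a,R)}|\nabla u(t)|^2\le4d_0^2+CT$ for all $a\in\Sigma$ and $t<T_\eps$. We use the inequality \cite{St}
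$$
\int_\Sigma|\nabla u|^4\le C_\Sigma\Big(\sup_a\int_{B(a,R)}|\nabla u|^2\Big)\int_\Sigma\big(|\nabla^2u|^2+R^{-2}|\nabla u|^2\big),
$$
the identity $|\Delta_\Sigma u|^2=|u\times\Delta_\Sigma u|^2+|\nabla u|^4$, and the dissipation of energy. If $d_0$ and $T$ are small, they show that $\nabla^2u$ and $\p_tu$ belong to $L^2([\eps,T_\eps)\times\Sigma)$. Thus $u$ extends continuously to $[\eps,T_\eps]$ with values in $H^1$, which contradicts Fact A. Hence $T_\eps>T$.

\step{Step 3: Passing to the limit.} Set $u^\eps(t):=u^\eps(\eps)$ for $0\le t\le\eps$. The maps $u^\eps-v$ are bounded in $L^\infty([0,T],H^1)$, and their time derivatives are bounded in $L^2([0,T],H^{-1})$. Along a sequence $\eps\to0$, the maps $u^\eps$ converge to a map $u$ in $\mathcal C([0,T],L^2_{\rm loc})$, and weakly in $H^1$ at each time. We can therefore pass to the limit in $u^\eps\times\nabla u^\eps$. By \eqref{eq:f} and \eqref{eq:init}, $u$ is a weak solution of \eqref{eq:sm} with $u(0)=v(0)$ and $E(u(t))\le E(v)+4\pi J$.

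For $t\ge\eps$, the maps $u^\eps$ satisfy \eqref{eq:asympt}. Indeed the $L^2$ norm is $O(t)$, and outside the discs $B_{r_0}$ the gradient is $O(\sqrt t)$ in $L^2$, by Proposition \ref{prop:gron}. Inside them we use \eqref{eq:tilde}, \eqref{eq:d} and $\|(\mathcal O-{\rm Id})\nabla Q_{z^*}\|_{L^2(B_{r_0})}\lesssim t$. By lower semicontinuity, $u$ satisfies \eqref{eq:asympt} on $(0,T]$.

\step{Step 4: Negative times.} The equation is invariant under $u(t)\mapsto-u(-t)$. Apply the above to $-v(-t)$, with the coordinates $\bar x$ and the bases $(-e_1,e_2,-e_3)$. In these frames the symmetry replaces $A$ by $\bar A$ and $Q_z$ by $Q_{\bar z}$. We obtain a solution on $[-T,0]$ whose parameter at time $-t$ is the conjugate of $i\bar At/|\log t|$, namely $z^*(-t)$. The two solutions agree at $t=0$ and are continuous in $L^2$, so together they form a weak solution on $[-T,T]$.\qed

\section{Proof of Theorem \ref{thm:1}}\label{sec:th1}

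If $u_0$ is constant and $u$ is a finite energy weak solution with datum $u_0$, then $u-u_0\in L^\infty_{\rm loc}(H^1)$ and $\p_tu\in L^\infty_{\rm loc}(H^{-1})$. Hence
$$
\frac d{dt}\|u-u_0\|_2^2=-2\int(u\times\nabla u)\cdot\nabla u=0,
$$
and $u=u_0$.

Otherwise, let $v$ be the local smooth solution with datum $u_0$. At each point $a$ of the non-empty open set $\{\nabla u_0\neq0\}$, choose a frame with $A\neq0$. Theorem \ref{thm:2} with $J=1$ provides a weak solution $u_a$ with datum $u_0$. We continue it from both ends of its interval of definition by the global weak solutions of \cite{SSB,Wa}, which preserves the bound $E\le E(u_0)+4\pi$. By \eqref{eq:asympt},
$$
\tfrac12|\nabla u_a(t)|^2\rightharpoonup\tfrac12|\nabla u_0|^2+4\pi\delta_a\qquad\text{as }t\downarrow0
$$
in the sense of measures. The restriction of $u_a$ to any interval $(0,T)$ therefore determines $a$.\qed

\end{document}
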